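# Agnostic Learning of Halfspaces in $\mathbb R^n$ under Arbitrary Distributions in Time $2^{\tilde O(n^{2/3})}$

Claude

*Autonomous unpublished manuscript*

## Abstract

Predicting as well as the best halfspace, with no assumption on the inputs or the labels, is a basic problem of learning theory. The best reported running time is exponential in the dimension $n$ for general inputs, and $2^{O(n/\log\log n)}$ on the Boolean cube. We give an algorithm that attains error $\mathrm{opt}+\varepsilon$ in time $\exp(n^{2/3}\,\mathrm{poly}(\log(nL),1/\varepsilon))$ under every distribution on points of $\mathbb R^n$ with $L$-bit coordinates. No margin or weight bound is required. The result extends to Boolean functions of $k$ halfspaces, with a factor $\mathrm{poly}(k)$ in the exponent. The method decomposes the unlabeled sample into weighted pieces on which the unknown halfspace is close to a polynomial of low degree.

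## 1 Introduction

A halfspace can be learned by linear programming when the labels are noiseless. In the agnostic model of Kearns, Schapire and Sellie (1994) the labels are arbitrary, and the learner must nearly match the error of the best halfspace. About $n/\varepsilon^2$ examples suffice, but the direct search for a good halfspace takes time exponential in $n$.

The usual remedy is to restrict the input distribution, or to assume a margin, so that the halfspace is close to a polynomial of low degree. For a general distribution this fails in two ways. The score $w\cdot x$ may range over many orders of magnitude, and much of its mass may lie in a very thin slab around zero.

In this paper we remove both obstacles by conditioning on $\tilde O(n^{2/3})$ bits of information about $x$ and guessing $\tilde O(n^{2/3})$ bits about $w$. We first condition until no cheap query about $x$ predicts the magnitude of the score. The points with the largest scores then carry substantial variance in only $\tilde O(n^{1/3})$ directions. A cross-moment of two independent noisy guesses locates these directions, and robust regression removes the extreme scores at all scales. If a thin slab remains, an estimator based on Stein's identity finds a direction that reduces the variance of the score.

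### 1.1 Related works

Kalai, Klivans, Mansour and Servedio (2008) introduced $L_1$ polynomial regression, which learns halfspaces agnostically under several well-behaved marginals. Shalev-Shwartz, Shamir and Sridharan (2011) treat arbitrary marginals with a margin. For the general problem, Daniely, Linial and Shalev-Shwartz (2014) record that the best known algorithm is exponential. Polynomial time is ruled out under standard assumptions (Daniely, 2016; Tiegel, 2023).

Several subexponential algorithms are recent. Diakonikolas, Kane and Ren (2025) and Chen, Patel and Servedio (2025) learn conjunctions agnostically in time $2^{\tilde O(n^{1/3})}$, by regression on suitable regions. With noiseless labels, Alman, Patel and Servedio (2026) learn functions of $k$ halfspaces in time $2^{\sqrt n(\log n)^{O(k)}}$; see also Patel and Vempala (2026) and Lu (2026). We use the device of Alman, Patel and Servedio of guessing a Gaussian vector that is weakly correlated with the target.

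The closest result is due to Esfandiari and Hajiaghayi (2026). They learn halfspaces and their compositions agnostically on $\{0,1\}^n$ in time $2^{O(n/\log\log n)}$, using the discreteness of the cube. Their bound allows much smaller $\varepsilon$ and larger $k$ than ours.

Our conditioning step builds on Gaussian pinning (Eldan, 2020; El Alaoui and Montanari, 2022), and is related to the reweighting of Barak, Kothari and Steurer (2017). Fourth cumulants and Stein's identity were used to find non-Gaussian directions by Cardoso and Souloumiac (1993) and Blanchard et al. (2006), respectively. We also adapt outlier removal from Dunagan and Vempala (2004), leverage reweighting from Cohen et al. (2015), alternating regression from Bhatia, Jain and Kar (2015), and an importance sampling bound from Chatterjee and Diaconis (2018).

### 1.2 Contribution

We show that Boolean functions of $k$ halfspaces are agnostically learnable, under every distribution on $L$-bit inputs, in time
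$$\exp\big(n^{2/3}\,\mathrm{poly}(k,1/\varepsilon,\log(nL))\big).$$
For fixed $k$ and $\varepsilon$ and polynomial $L$, this lowers the exponent from $n/\log\log n$ to $\tilde O(n^{2/3})$ and removes the restriction to the cube. The learner is improper. Its main component is a label-free construction of one linear space of functions that approximates any given halfspace.

### 1.3 Notation and Organization

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_F$ for the Frobenius norm of a matrix or tensor. The orthogonal projection onto $\mathcal V$ is $\Pi_{\mathcal V}$. Mutual information is $I(\cdot\,;\cdot)$, and a tilde on a random object denotes an independent copy. The letters $C$ and $c$ denote large and small absolute constants, which may change between occurrences.

Section 2 sets up the model. Section 3 constructs the features, and Section 4 gives the prediction rule. Section 5 states the guarantees and Section 6 concludes. All proofs are in the Appendix.

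## 2 Model

Examples $(x,y)$ are drawn independently from an unknown distribution on $\mathbb Q^n\times\{\pm1\}$, with coordinates of bit length at most $L$. Let $\mathrm{opt}$ be the least error of a function $g(f_1,\dots,f_k)$, where $g$ is Boolean and the $f_i$ are affine halfspaces with arbitrary real weights.

We count operations in real arithmetic. Gaussian sampling, eigendecomposition, and linear and semidefinite programming are treated as polynomial-time primitives.

### 2.1 Scores on a finite sample

Append a coordinate $1$, clear denominators, and rename the dimension $n$. On a finite set of inputs, the labels of a halfspace define a feasible system $\pm w\cdot x\ge1$. By Cramer's rule we may therefore assume
$$x,w\in\mathbb Z^n,\qquad |x|,|w|\le 2^B,\qquad t(x):=w\cdot x\neq0,$$
where $8\le B\le\mathrm{poly}(n,L)$. Put
$$J=\lfloor\log_2|t|\rfloor\in\{0,\dots,2B\},\qquad \ell=\log(nB/\varepsilon),\qquad 0<\varepsilon\le 1/2 .$$
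From now on $\tilde O$ hides factors $(\ell/\varepsilon)^{O(1)}$. These never depend on the number of points.

A *state* is a probability distribution $\pi$ on the finite set. It is *solved* for $w$ if some univariate polynomial $p$ of degree at most $d$ satisfies
$$|p(t)|\le1\ \text{ on }\operatorname{supp}\pi,\qquad \mathbb E_\pi|p(t)-\operatorname{sgn}t|\le\varepsilon .$$
The degree $d=\tilde O(\sqrt n)$ is fixed in Section 3.4.

### 2.2 Queries and guesses

Our procedures use two kinds of random step.

* A *query* applies a known random channel to $x\sim\pi$, draws its outcome $U$, and replaces $\pi$ by the posterior given $U$. Its cost is $I(x;U)$.
* A *guess* is a draw from a known distribution. It leaves $\pi$ unchanged.

The learner executes these steps as stated, without access to $w$. We call this a *blind run*.

For the analysis we use a *guided run*. Here each guess is conditioned on a success event, which may depend on $w$ and on the history. The cost of the guess is $\log(1/\Pr(\text{success}))$. Guessing a parameter means drawing it uniformly from its range, and guessing a decision means tossing a fair coin.

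In both kinds of run the state is a martingale. Thus a point drawn from the final state has the initial state as its marginal law.

## 3 Estimation

### 3.1 The covariance query $U_\rho$

Let $X=X(x)\in\mathbb R^n$ satisfy $\mathbb EXX^\top\preceq I$ and $|X|\le R$, where $R^2\ge n$. Let $\rho\ge1$. If $\rho\ge4R^2$, the query $U_\rho$ reveals nothing.

Otherwise draw $\nu$ uniformly from $[1/\rho,2/\rho]$. Reveal $\nu$ and $Y=X+\nu^{-1/2}G$, where $G$ is standard Gaussian. Write $m$ and $\Sigma$ for the current posterior mean and covariance, and put $\bar X=X-m$. Test the conditions
$$\|\Sigma\|\le\rho,\qquad \operatorname{Var}(\bar X^\top A\bar X)\le\rho\operatorname{tr}\big(A(\Sigma+I)A\big)\quad\text{for all symmetric }A. \tag{1}$$
Both tests are eigenvalue problems.

If a test fails, let $q$ be the offending linear or quadratic function, standardized to mean $0$ and variance $1$. Reveal a sign that equals $\pm1$ with probability $(1\pm\vartheta q)/2$, where $\vartheta=1/(16R^2)$. Repeat until (1) holds.

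We call an outcome $U$ of the whole query a *cell*, and write $m_U,\Sigma_U$ for its moments.

### 3.2 Tail subspace $\mathcal S$

**Normalization.** Start with weights $a(x)=1$, and let $M=\mathbb E[a^2xx^\top]+4^{-B}I$. While some point has leverage $a^2x^\top M^{-1}x>16n$, halve its $a^2$ and update $M$. Each point is halved at most $4B$ times.

Since $M$ only decreases, every point with $a<1$ ends with leverage above $8n$. The mean leverage is at most $n$. Hence $X=aM^{-1/2}x$, $H=4^{-B}M^{-1}$ and $w_*=M^{1/2}w$ satisfy
$$\begin{gathered}\mathbb EXX^\top+H=I,\qquad |X|^2\le16n,\qquad \Pr(a<1)\le\tfrac18,\\ H\succeq2^{-4B-1}I,\qquad w_*\cdot X=at,\qquad w_*^\top Hw_*\le1 .\end{gathered}\tag{2}$$

Choose the following parameters, in this order:
$$\alpha=\frac c\ell,\quad \gamma=\frac{c\alpha}\ell,\quad k_0=\Big\lceil\frac{C\ell^2}{\gamma^2}\Big\rceil,\quad \Lambda=Ck_0^2,\quad \theta=\frac{\gamma}{40\Lambda},\quad h=\frac\theta2,\quad b=\frac{1600\Lambda^2}{\gamma^2}\,n^{1/3}.$$

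**One extraction.** We are given a subspace $\mathcal W$ and a number $r\ge\max(b,\dim\mathcal W)$. Guess a power of two $Q\in[1,16n]$. Let $\rho$ be the least power of two that is at least $10n^{1/3}Q/\gamma$, and put $\sigma_0=Q/\Lambda$.

As a further guess, simulate $\lceil C\rho\ell/\gamma\rceil$ independent cells of $U_\rho$. Let $\hat{\mathbb E}$ average over these cells and their posteriors. Define
$$Z=\Pi_{\mathcal W}(X-m_U),\qquad \chi=\mathbb 1\{|Z|^2\le r\sigma_0\},$$
$$\Sigma=\mathbb E[ZZ^\top|U],\qquad \Sigma'=\mathbb E[\chi ZZ^\top|U],\qquad \Xi=ZZ^\top-\Sigma .$$
Guess independent $y,y'\sim N(0,s_0I_{\mathcal W})$, where $1/s_0=\rho/\sigma_0+\sqrt{\rho r/\sigma_0}$. Form the cross-moment matrix
$$\mathsf C(y,y')=\hat{\mathbb E}\big[\chi\,(y^\top\Xi y')ZZ^\top-\Sigma(yy'^\top+y'y^\top)\Sigma'\big]. \tag{3}$$
Return the span $\mathcal V$ of its left singular vectors with singular value above $\sigma_1=Q/\sqrt\Lambda$. Abort if $\dim\mathcal V>r/(2k_0)$.

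**Halving.** Start with $\mathcal S=\mathbb R^n$ and $r=n$. While $r\ge b$, do the following.

1. Set $\mathcal W=\mathcal S$.
2. Perform at most $k_0$ extractions, guessing when to stop. After each, replace $\mathcal W$ by $\mathcal W\cap\mathcal V^\perp$.
3. Replace $\mathcal S$ by the sum of the extracted spaces, and halve $r$.

At the end $\dim\mathcal S\le b$.

### 3.3 Trimmed set $K_*$

We keep the normalization (2). For a set $K$ of points, write
$$M_K=\mathbb E[\mathbb 1_KXX^\top]+H,\qquad |u|_K^2=u^\top M_Ku .$$
The same notation applies to weights $\kappa$ in place of $\mathbb 1_K$. To *prune* $K$ is to delete, one at a time, points with $X^\top M_K^{-1}X>p_*:=Cn^2B$ until none is left.

For a subspace $\mathcal O$, weights $\kappa:K\to[0,1]$ are *admissible on $\mathcal O$* if $M_K-M_\kappa\preceq M_K/100$ as quadratic forms on $\mathcal O$.

The routine $\mathrm{Fit}(e,\mathcal O)$ starts from the minimizer $u$ of $|u|_K$ on $e+\mathcal O$. It then alternates, $CB$ times, between minimizing $|u|_\kappa^2$ over admissible $\kappa$ and minimizing it over $u\in e+\mathcal O$. It returns $u$.

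The routine $\mathrm{Trim}(e,\mathcal O,\sigma)$, for $\mathcal O\supseteq\mathcal S^\perp$, repeats three steps. It ends after a repetition with $j=0$.

1. Guess an integer $0\le j\le C(B+\ell)$. Put $r=2^jp_*\sigma$ and $u_1=\mathrm{Fit}(e,\mathcal O)$.
2. Guess $z$ uniformly in the ball $|z|_K\le5r$ of the $M_K$-orthogonal complement of $\mathcal S^\perp$ in $\mathcal O$. Put $u_2=\mathrm{Fit}(u_1+z,\mathcal S^\perp)$.
3. Delete from $K$ the points with $|u_2\cdot X|>r/4$, and prune.

Let $e_1,e_2,\dots$ be an orthonormal basis of $\mathcal S$, and put $\mathcal O_i=\mathcal S^\perp+\mathrm{span}(e_1,\dots,e_i)$. Start with $K=\operatorname{supp}\pi$. For each $i$ in turn, guess a power of two $\sigma\in[2^{-2B-1},2]$ and call $\mathrm{Trim}(e_i,\mathcal O_{i-1},\sigma)$.

Finally, guess a power of two $\tau\in[2,2^{2B+1}]$ and call $\mathrm{Trim}(0,\mathbb R^n,2\tau)$. Return $K_*=K\cap\{a=1\}$. Abort if the total number of repetitions exceeds $Cb\ell$.

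### 3.4 Variance reduction

Set
$$\beta=\frac{\varepsilon^2}{50},\quad \mu=\frac{\beta^2}4,\quad k_1=\Big\lceil\frac{C\ell}{\beta^2}\Big\rceil,\quad \zeta=\min\Big(c\beta^4,\frac h{8k_1}\Big),\quad d=\Big\lceil\frac{C\sqrt n}{\zeta\mu\varepsilon}\Big\rceil .$$
Let $\rho=n^{1/3}$ and $s=n^{-2/3}(\varepsilon/\ell)^C$. We perform at most $k_1$ rounds, guessing before each whether to stop. A round has three steps.

1. Center and whiten $x$ on its affine span, obtaining $X_0$. Query whether $|X_0|^2\le n/\zeta$. If not, leave the procedure.
2. Query $U_\rho$ for $X_0/\sqrt2$. With the resulting moments, put $X=(\Sigma+\zeta I)^{-1/2}(X_0/\sqrt2-m)$.
3. Let $U$ now denote the query $U_\rho$ for this $X$. Guess which of two options to take.
   * (A) Query $U$.
   * (B) Guess $y\sim N(0,sI)$, compute the unit vector $\hat r$ defined below, and query $\lfloor\hat r\cdot X/\sqrt\zeta\rfloor$.

For option (B), let $X,X'$ be independent draws from the posterior given $U$, and let $D=X-X'$. Define
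$$r(y)=\mathbb E\Big[e^{\,iy\cdot D+s|D|^2/2}\big(2\Sigma_U(y-isD)+iD\big)\Big]. \tag{4}$$
This vector is real, because $D$ is symmetric given $U$. We estimate it from $\exp(\tilde O(n^{1/3}))$ simulations of $(U,D)$, which count as part of the guess. Then $\hat r$ is the normalized real part of the estimate.

### 3.5 Feature space $\mathcal F$

A *pass* normalizes the state as in (2), and then guesses which of two actions to take.

* (I) Guess a power of two $\rho\in[1,64n)$ and query $U_\rho$.
* (II) Construct $\mathcal S$ and $K_*$, and query whether $x\in K_*$. If it is, run the variance reduction.

A *stage* repeats passes, guessing before each whether to stop. A *run* consists of $k$ stages, one for each halfspace. It starts from the empirical distribution $\pi_0$ and is cut off after $k\,\tilde O(n^{2/3})$ passes.

Perform $\exp(k\,\tilde O(n^{2/3}))$ independent blind runs, with final states $\pi_1,\pi_2,\dots$. Let $\mathcal F$ be the span of the functions
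$$x\mapsto\frac{\pi_j(x)}{\pi_0(x)}\,P(x),\qquad P\text{ a monomial of degree at most }kd .$$

## 4 Prediction

Let $\mathsf D$ be the resulting bound on $\dim\mathcal F$. Put $N_1=\lceil C\mathsf D/\varepsilon^2\rceil$, and store $N=\lceil N_1/\varepsilon\rceil$ labeled examples together with a random seed.

To classify a new point $x$, construct $\mathcal F$ from the $N+1$ unlabeled points, including $x$. Draw $N_1$ stored examples with replacement, and find $F\in\mathcal F$ minimizing $\sum_i|F(x_i)-y_i|$. Choose the threshold $\xi\in[-1,1]$ for which $\operatorname{sgn}(F-\xi)$ makes the fewest errors on them. Output $\operatorname{sgn}(F(x)-\xi)$.

## 5 Asymptotic properties

The first two theorems concern states with the following property. It is not a restriction on the data, because a guided run takes action (I) whenever it fails.

**Assumption 5.1 (Regular state).** With $X$ as in (2), every power of two $\rho\ge1$ satisfies
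$$I(J;U_\rho)\le\frac{\theta^2n^{1/3}}{2\rho}.$$

Let $j_*$ be the least integer with $\Pr(J>j_*)\le h$. Put $\mathcal A=\{J>j_*\}$ and $\tau=2^{j_*+1}$. Then $|t|<\tau$ outside $\mathcal A$, and $\Pr(|t|\ge\tau/2)>h$.

**Theorem 5.2.** Under Assumption 5.1, the procedure of Section 3.2 can be guided, at cost $\tilde O(n^{2/3})$, so that
$$\mathbb E[\mathbb 1_{\mathcal A}(u\cdot X)^2]\le|u|^2/400\qquad\text{for all }u\in\mathcal S^\perp .$$

Thus the largest scores can distort a regression only through the few directions in $\mathcal S$. The next theorem removes the extreme scores at a cost that depends only polylogarithmically on the number of scales.

**Theorem 5.3.** Given such an $\mathcal S$, the procedure of Section 3.3 can be guided, at cost $\tilde O(b^2)=\tilde O(n^{2/3})$, so that $\Pr(K_*)\ge3/4$ and $|t|\le2p_*\tau$ on $K_*$.

**Theorem 5.4.** Suppose that $|t|\le2p_*\tau$ on the support of the state. The procedure of Section 3.4 can be guided, at expected cost $\tilde O(n^{2/3})$, so that a point $x$ drawn from the final state satisfies
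$$\Pr\big(|t(x)|\ge\tau/2\text{ and the final state is unsolved}\big)\le h/4 .$$

Consequently, each pass either reveals information about $J$ or solves part of the mass. Since $J$ has entropy $O(\log B)$, this gives the approximation theorem.

**Theorem 5.5.** For any $N$ input points, $\mathcal F$ has dimension at most $\mathsf D=\exp(k\,\tilde O(n^{2/3}))$ and is constructed in expected time $\mathrm{poly}(N)\exp(k\,\tilde O(n^{2/3}))$. Every Boolean function $f$ of $k$ halfspaces satisfies
$$\mathbb E\min_{F\in\mathcal F}\mathbb E_{\pi_0}|F-f|\le(k+4)\varepsilon .$$

**Theorem 5.6 (Main theorem).** There is a learner that, for every distribution as in Section 2, outputs with probability at least $1-\delta$ a hypothesis of error at most $\mathrm{opt}+\varepsilon$. Its sample size, its running time and the time to evaluate the hypothesis are at most
$$\exp\Big(n^{2/3}\big(k\log(2nL)/\varepsilon\big)^{O(1)}\Big)\cdot\mathrm{polylog}(2/\delta).$$

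## 6 Summary

We have shown that halfspaces, and Boolean functions of a few halfspaces, can be learned agnostically under arbitrary distributions in time $2^{\tilde O(n^{2/3})}$. The features are built without labels, and one $L_1$ regression then makes the prediction.

We have not optimized the power of $k/\varepsilon$. The exponent also contains a power of $\log L$, so the theorem does not cover inputs of unbounded precision. It remains open whether $n^{2/3}$ can be lowered, for general inputs, to the $\tilde O(\sqrt n)$ known for noiseless labels.

## Appendix A. Proofs

### A.1 Covariance queries

We use three elementary facts. For random real or complex vectors $\xi,\xi'$, Cauchy–Schwarz gives
$$\|\mathbb E\,\xi\otimes\xi'\|_F^2\le\|\mathbb E\xi\xi^*\|\;\mathbb E|\xi'|^2 . \tag{5}$$
For a random matrix $\Sigma\succeq0$, we have $\operatorname{tr}\Sigma\tilde\Sigma\ge0$, and hence
$$\|\mathbb E\,\xi\otimes\Sigma\|_F^2\le\mathbb E\big[|\xi||\tilde\xi|\operatorname{tr}\Sigma\tilde\Sigma\big]\le\|\mathbb E\Sigma\|\;\mathbb E\big[|\xi|^2\operatorname{tr}\Sigma\big]. \tag{6}$$
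Finally, data processing for relative entropy shows that, for any event $\mathcal E$,
$$N(z,sI)(\mathcal E)\ge\tfrac12\quad\Longrightarrow\quad N(0,sI)(\mathcal E)\ge\tfrac14e^{-|z|^2/s}. \tag{7}$$

**Lemma A.1.** Suppose $\log R=O(\ell)$. The query $U_\rho$ ends in a state satisfying (1), takes $\mathrm{poly}(R)$ steps in expectation, and costs $O(R^2\ell/\rho)$.

*Proof.* For $\rho\ge4R^2$, (1) follows from $|\bar X|\le2R$. Otherwise the Gaussian observation costs at most $n/\rho$.

An offending function has $|q|\le8R^2$, so $\vartheta|q|\le1/2$. Each sign is uniform, costs at most $\vartheta^2$, and changes $\pi$ to $(1\pm\vartheta q)\pi$. With $g=\mathbb Eq\bar X$ and $\Delta=\mathbb Eq\bar X\bar X^\top$, the new moments are
$$m\pm\vartheta g,\qquad \Sigma\pm\vartheta\Delta-\vartheta^2gg^\top,$$
and $\pm\vartheta\Delta\preceq\Sigma/2$.

Let $f(S)=\operatorname{tr}[(S+I)\log(S+I)]$. For $0\preceq S\preceq\frac32\Sigma$, its gradient has norm at most $\ell_0=1+\log(1+2R^2)$. If $a_i$ are the eigenvalues of $S+I$, its second derivative in direction $\Delta$ is
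$$\sum_{i,j}\Delta_{ij}^2\frac{\log a_i-\log a_j}{a_i-a_j}\ \ge\ \sum_{i,j}\frac{2\Delta_{ij}^2}{a_i+a_j}\ \ge\ \frac{(\operatorname{tr}A\Delta)^2}{\operatorname{tr}(A(S+I)A)} .$$
If $q$ comes from an offending matrix $A$, then $(\operatorname{tr}A\Delta)^2=\operatorname{Var}(\bar X^\top A\bar X)$, so the last ratio is at least $2\rho/3$. If $q$ is linear, then $|g|^2\ge\rho$.

In either case $\Psi=f(\Sigma)+(\ell_0+1)|m|^2$ increases by at least $\vartheta^2\rho/3$ in expectation. Since $0\le\Psi\le CR^2\ell_0$, the expected number of signs is at most $CR^2\ell_0/(\vartheta^2\rho)$. ∎

**Lemma A.2.** Suppose also that $\rho<4R^2$, and that $\operatorname{Var}(X^\top AX)\le\rho_0\|A\|_F^2$ for all symmetric $A$. Let $D$ be the difference of two independent draws from a random cell, and let $\Omega=D\cdot\tilde D$. Then
$$\mathbb Ee^{u\Omega}\le e^{8\rho R^2u^2}\quad(u\in\mathbb R),\qquad \mathbb E\Omega^4\le C(R^4+n\rho^3+n\rho\rho_0).$$

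*Proof.* The pairs $(X,U)$ and $(X',U)$ have the same law. Thus $D=\nu^{-1/2}(G'-G)$, where each of $G,G'$ is standard Gaussian given $\nu$. Cauchy–Schwarz gives $\mathbb Ee^{z\cdot D}\le e^{2\rho|z|^2}$. Since $|\tilde D|\le2R$, the first bound follows.

For the second, let $m(Y)$, $\Gamma$ and $\kappa_4$ be the mean, covariance and fourth cumulant of $X$ given $(\nu,Y)$ alone. Put $V=X-m(Y)$. Then $D=V-V'$, where $V'$ has the law of $V$, so
$$\mathbb E\Omega^4\le256\,\mathbb E(V\cdot\tilde V)^4=256\,\|\mathbb EV^{\otimes4}\|_F^2 .$$
The tensor $\mathbb EV^{\otimes4}$ is $\mathbb E\kappa_4$ plus three index permutations of $\mathbb E\,\Gamma\otimes\Gamma$.

The posterior is an exponential family with parameter $\nu Y$, so $\kappa_4=\nu^{-3}\nabla^3m(Y)$. Integration by parts in $G$ gives
$$\mathbb E[\kappa_4\mid\nu]=\nu^{-3/2}\,\mathbb E[m(Y)\otimes H_3(G)\mid\nu],$$
where $H_3$ is the third Hermite tensor. By (5), $\|\mathbb E\kappa_4\|_F^2\le6\rho^3n$.

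The standard Gaussian channel identity $\frac{d}{d\nu}\mathbb E\operatorname{tr}\Gamma=-\mathbb E\|\Gamma\|_F^2$ holds at fixed $\nu$ (see El Alaoui and Montanari, 2022). Averaging over $\nu$ gives $\mathbb E\|\Gamma\|_F^2\le\rho n$. Moreover $0\le\operatorname{tr}\Gamma\tilde\Gamma\le\mathbb E[\tilde X^\top\Gamma\tilde X\mid\Gamma,\tilde\nu,\tilde Y]$. Therefore
$$\|\mathbb E\,\Gamma\otimes\Gamma\|_F^2=\mathbb E(\operatorname{tr}\Gamma\tilde\Gamma)^2\le\mathbb E\big[(\operatorname{tr}\Gamma)^2+\rho_0\|\Gamma\|_F^2\big]\le R^4+n\rho\rho_0 .\qquad∎$$

### A.2 Tail subspace

Let $S_{\mathcal W}$ be the compression of $\mathbb E[\mathbb 1_{\mathcal A}XX^\top]$ to $\mathcal W$. Put $p=\lceil\log n\rceil+1$ and $\Theta=S_{\mathcal W}^p/\operatorname{tr}S_{\mathcal W}^p$.

**Lemma A.3.** Under Assumption 5.1, suppose $\|S_{\mathcal W}\|>\alpha$. With probability $\exp(-\tilde O(n^{2/3}))$, an extraction returns $\mathcal V$ with
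$$\dim\mathcal V\le r/(2k_0),\qquad \operatorname{tr}(\Theta\Pi_{\mathcal V})\ge c\gamma^2 .$$

*Proof.* *Step 1: a level of the tail.* The function $q=X^\top\Theta X$ is at most $16n$. By the power mean inequality,
$$\mathbb E\mathbb 1_{\mathcal A}q=\operatorname{tr}S_{\mathcal W}^{p+1}/\operatorname{tr}S_{\mathcal W}^p\ge\alpha n^{-1/p}\ge\alpha/e .$$
Values $q<1$ contribute at most $h$. So for some power of two $Q$, the event $\mathcal E=\mathcal A\cap\{Q\le q<2Q\}$ has probability at least $\eta:=\gamma/Q$. Guess this $Q$. Then $\eta\le h$ and $10n^{1/3}\le\rho\eta\le20n^{1/3}$.

Call a cell *exposed* if $\Pr(\mathcal A|U)>\theta$. By data processing and Pinsker's inequality, $I(J;U)\ge\frac{\theta^2}2\Pr(\text{exposed})$. Hence exposed cells have probability at most $n^{1/3}/\rho\le\eta/10$.

The part of $\mathcal A$ in unexposed cells with $m_U^\top\Theta m_U\ge Q/4$ has probability at most $4\theta/Q\le\eta/10$. The rest of $\mathcal E$ has probability at least $0.8\eta$, and on it $Z^\top\Theta Z\ge Q/4$.

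For $g\sim N(0,\Theta)$ and fixed $Z$, with probability at least $0.8$ we have both $|g|^2\le10$ and $(g\cdot Z)^2\ge Z^\top\Theta Z/100$. By averaging, there is $v\in\mathcal W$ with $|v|\le1$ such that $(v\cdot Z)^2\ge cQ$ on a subevent of probability at least $0.64\eta$.

*Step 2: good cells.* Call a cell *good* if it is unexposed, $v^\top\Sigma v\le\sigma_0$, and $\operatorname{tr}\Sigma\le r\sigma_0/2$. By Markov's inequality, the last two conditions fail with probability at most $3\Lambda/Q$. So bad cells have probability at most $4\Lambda\eta/\gamma\le1/20$. Unexposed bad cells contain a part of $\mathcal A$ of probability at most $3\theta\Lambda/Q\le\eta/10$.

By (1), Chebyshev's inequality and $r\ge b$,
$$\Pr\big(|Z|^2-\operatorname{tr}\Sigma>r\sigma_0/2\big)\le\frac{8\rho}{r\sigma_0^2}\le\frac\eta{10}.$$
We are left with an event $\mathcal E'$ of probability at least $0.44\eta$ on which the cell is good, $\chi=1$, $(v\cdot Z)^2\ge cQ$ and $Z^\top\Theta Z\ge Q/4$. The matrices $F_U=\mathbb E[\mathbb 1_{\mathcal E'}ZZ^\top|U]\preceq\Sigma$ satisfy $\mathbb E\operatorname{tr}\Theta F_U\ge\gamma/10$.

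All the simulated cells are good with probability $\exp(-\tilde O(\rho\eta))=\exp(-\tilde O(n^{1/3}))$. Given this, they are independent, with $0\preceq\Sigma\preceq\rho I$ and mean at most $2I$. The matrix Chernoff bound (Tropp, 2012) says that an average of $j$ such matrices has norm above $4$ with probability at most $ne^{-cj/\rho}$. Together with the scalar Chernoff bound, we obtain with constant probability
$$\hat{\mathbb E}\Sigma\preceq4I,\qquad \operatorname{tr}\Theta F\ge\gamma/20,\quad\text{where }F=\hat{\mathbb E}F_U .$$
Fix such cells. By (1) and duality, every function $\psi$ satisfies
$$\|\hat{\mathbb E}\psi\Xi\|_F^2\le5\rho\,\hat{\mathbb E}\psi^2 . \tag{8}$$

*Step 3: signal and noise.* Let $P=\hat{\mathbb E}[\chi(v\cdot Z)^2ZZ^\top]$. Because all cells are good,
$$F\preceq CP/Q,\qquad \operatorname{tr}P\le4r\sigma_0,\qquad \|\mathsf C(v,v)-P\|\le12\sigma_0 .$$
Suppose for now that $y=v+\sqrt{s_0}\,G$ and $y'=v+\sqrt{s_0}\,G'$, with $G,G'$ independent standard Gaussians. Then
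$$\mathsf N:=\mathsf C(y,y')-\mathsf C(v,v)=\sqrt{s_0}\,\mathsf C(v,G+G')+s_0\,\mathsf C(G,G').$$
Fix $u\in\mathcal W$ and let $\psi=\chi\,u\cdot Z$. Expanding (3) gives
$$\mathsf C(v,G)u=\Big(\hat{\mathbb E}[\psi\,(v\cdot Z)\,\Xi]-\hat{\mathbb E}[\Sigma'uv^\top\Sigma]-\hat{\mathbb E}[\Sigma vu^\top\Sigma']\Big)G .$$
We have $\hat{\mathbb E}[\Sigma vv^\top\Sigma]\preceq4\sigma_0I$ and $\hat{\mathbb E}|\Sigma'u|^2\le4\rho|u|^2$. So (8) and (5) yield
$$\mathbb E|\mathsf C(v,G)u|^2\le C\rho\,(u^\top Pu+\sigma_0|u|^2).$$
For $\mathsf C(G,G')u$, apply (8) to each coordinate of $\psi Z$ in the first term of (3), and apply (6) with $\xi=\Sigma'u$ to the other two terms. This gives $\mathbb E|\mathsf C(G,G')u|^2\le C\rho r\sigma_0|u|^2$. By the choice of $s_0$,
$$\mathbb E|\mathsf Nu|^2\le C\sigma_0\,(u^\top Pu+\sigma_0|u|^2). \tag{9}$$

*Step 4: the subspace.* Summing (9) over a basis of $\mathcal W$ gives $\|\mathsf N\|_F^2\le Cr\sigma_0^2$ with probability at least $0.9$. Weyl's inequalities then give
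$$\dim\mathcal V\le\frac{3\operatorname{tr}P}{\sigma_1}+\frac{9\|\mathsf N\|_F^2}{\sigma_1^2}\le\frac{Cr}{\sqrt\Lambda}\le\frac r{2k_0}.$$

Take an independent $g\sim N(0,\Theta)$ and put $u=(P+\sigma_1I)^{-1}Fg$. Since $F\preceq CP/Q$ and $F\preceq4I$,
$$u^\top(P+\sigma_1I)u\le C|g|^2/Q .$$
By the definition of $\mathcal V$, we have $|\Pi_{\mathcal V^\perp}Fg|\le C\sigma_1|u|+|\mathsf Nu|$. By (9), with probability at least $0.9$ over $G,G'$,
$$\mathbb E_g|\Pi_{\mathcal V^\perp}Fg|^2\le C\sigma_1/Q=C\Lambda^{-1/2}.$$
On this event,
$$\gamma/20\le\mathbb E_g[g\cdot Fg]\le4\sqrt{\operatorname{tr}\Theta\Pi_{\mathcal V}}+C\Lambda^{-1/4},$$
which gives $\operatorname{tr}\Theta\Pi_{\mathcal V}\ge c\gamma^2$.

Finally, $\rho/\sigma_0=\tilde O(n^{1/3})$ and $r\le n$, so $1/s_0=\tilde O(n^{2/3})$. By (7), centered guesses $y,y'$ succeed with the stated probability. ∎

**Proof of Theorem 5.2.** Extract while $\|S_{\mathcal W}\|>\alpha$. For $\mathcal W'=\mathcal W\cap\mathcal V^\perp$, Jensen's inequality in an eigenbasis of $S_{\mathcal W'}$ gives
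$$\operatorname{tr}S_{\mathcal W'}^p\le\operatorname{tr}(\Pi_{\mathcal W'}S_{\mathcal W}^p)\le(1-c\gamma^2)\operatorname{tr}S_{\mathcal W}^p .$$
This trace starts at most $n$, and it exceeds $\alpha^p$ as long as we continue. So $k_0$ extractions suffice.

The final $\mathcal S^\perp$ is the orthogonal sum of $O(\ell)$ spaces $\mathcal W$, each with $\|S_{\mathcal W}\|\le\alpha$. The norm of a positive semidefinite matrix is at most the sum of the norms of its diagonal blocks. Here that sum is $O(\ell\alpha)\le1/400$. There are $\tilde O(1)$ extractions in all, which gives the cost. ∎

### A.3 Trimming

**Lemma A.4.** Let $K'\subseteq K$ be admissible on $\mathcal O$, and let $u_*\in e+\mathcal O$. Then
$$|\mathrm{Fit}(e,\mathcal O)-u_*|_K\le3|u_*|_{K'}.$$

*Proof.* Put $\kappa_*=\mathbb 1_{K'}$ and $\lambda=|u_*|_{K'}$. Let $u$ be the current iterate, let $\Delta=|u-u_*|_K$, and let $\kappa$ be the next weights.

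Cancel the common part in the inequality $|u|_\kappa^2\le|u|_{\kappa_*}^2$. Admissibility of $\kappa$ gives
$$\mathbb E[\kappa(1-\kappa_*)(u\cdot X)^2]\le\mathbb E[\kappa_*(1-\kappa)(u\cdot X)^2]\le(\lambda+0.1\Delta)^2 .$$
Admissibility of $\kappa_*$ then gives $\mathbb E[\kappa(1-\kappa_*)(u_*\cdot X)^2]\le(\lambda+0.2\Delta)^2$. Hence $|u_*|_\kappa\le2\lambda+0.2\Delta$.

The next iterate is a least squares solution, so it lies within $|u_*|_\kappa$ of $u_*$ in the norm $|\cdot|_\kappa$. Its error in $|\cdot|_K$ is therefore at most $2.1\lambda+0.21\Delta$. By (2), the initial error is at most $|u_*|\le2^{2B+1}\lambda$. So $CB$ iterations suffice. ∎

Let $K_0$ be the result of pruning the complement of $\mathcal A$. Deleting a point $x$ multiplies $\det M_K$ by at most $e^{-p_*\pi(x)}$. By (2), the deleted mass is therefore at most $CnB/p_*\le1/(6400n)$. It follows that
$$\Pr(K_0)\ge\tfrac78,\qquad |w_*|_{K_0}\le2\tau,\qquad I-M_{K_0}\preceq I/200\ \text{ on }\mathcal S^\perp .$$
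Consequently every $K\supseteq K_0$ satisfies
$$M_K-M_{K_0}\preceq M_K/199\quad\text{on }\mathcal S^\perp . \tag{10}$$
Pruning such a $K$ never deletes a point of $K_0$, because $M_K\succeq M_{K_0}$.

For $K\supseteq K_0$ and $\mathcal O\supseteq\mathcal S^\perp$, define
$$\Phi(K,\mathcal O)=\log\frac{\det M_K|_{\mathcal O}}{\det M_K|_{\mathcal S^\perp}}-\log\frac{\det M_{K_0}|_{\mathcal O}}{\det M_{K_0}|_{\mathcal S^\perp}} .$$
Schur complements are monotone. So $\Phi\ge0$, and $\Phi$ does not increase when $K$ shrinks.

**Lemma A.5.** Let $K\supseteq K_0$ be pruned, and let $u_*\in e+\mathcal O$ satisfy $|u_*|_{K_0}\le\sigma$. Then $\mathrm{Trim}(e,\mathcal O,\sigma)$ can be guided, at cost $O(b\ell)$ per repetition, so that:

* $K\supseteq K_0$ throughout;
* every repetition but the last lowers $\Phi(K,\mathcal O)$ by at least $1/250$;
* at the end, $|u_*\cdot X|\le p_*\sigma$ on $K$.

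*Proof.* Guess the least $j\ge0$ for which $K'=\{x\in K:|u_*\cdot X|\le r\}$ is admissible on $\mathcal O$. By (2), this $j$ lies in the allowed range. We have $|u_*|_{K'}^2\le r^2+\sigma^2$, so Lemma A.4 gives $|u_1-u_*|_K\le5r$.

The complement in step 2 has dimension at most $b$. With probability at least $(Cp_*)^{-b}$, the guess $z$ is within $r/p_*$ of the corresponding component of $u_*-u_1$. In that case some $u'\in u_1+z+\mathcal S^\perp$ has $|u'-u_*|_K\le r/p_*$, and so $|u'|_{K_0}\le2r/p_*$.

By (10), $K_0$ is admissible on $\mathcal S^\perp$. Lemma A.4 gives $|u_2-u_*|_K\le7r/p_*$. Since $K$ and $K_0$ are pruned,
$$|(u_2-u_*)\cdot X|\le\frac{7r}{\sqrt{p_*}}\le\frac r{16}\ \text{ on }K,\qquad |u_*\cdot X|\le\sqrt{p_*}\,\sigma\le\frac r{16}\ \text{ on }K_0 .$$
Step 3 therefore keeps $K_0$, and leaves a set $K^+$ on which $|u_*\cdot X|\le r/2$. This settles the case $j=0$.

If $j>0$, minimality of $j$ shows that $K^+$ is not admissible on $\mathcal O$. Take an $M_K$-orthonormal basis of $\mathcal O$ whose first block spans $\mathcal S^\perp$, and let $\Delta\succeq0$ represent $M_K-M_{K^+}$. Then $\|\Delta\|>1/100$, while $\|\Delta_{11}\|\le1/199$ by (10). Hence $\|\Delta_{22}\|\ge1/250$. The old Schur complement is $I$ and the new one is at most $I-\Delta_{22}$, which proves the decrease. ∎

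**Proof of Theorem 5.3.** The initial set $K$ is pruned, by (2). In call $i$, let $u_*$ minimize $|\cdot|_{K_0}$ on $e_i+\mathcal O_{i-1}$, and guess $\sigma\in[|u_*|_{K_0},2|u_*|_{K_0})$. After the call, $|u_*|_K\le4p_*|u_*|_{K_0}$.

The ratio $\det M_K|_{\mathcal O_i}/\det M_K|_{\mathcal O_{i-1}}$ equals the minimum of $|\cdot|_K^2$ on $e_i+\mathcal O_{i-1}$, and likewise for $K_0$. Thus, at that moment,
$$\Phi(K,\mathcal O_i)\le\Phi(K,\mathcal O_{i-1})+2\log(4p_*).$$
In the last call take $u_*=w_*$.

The potential starts at $0$ and rises by $O(b\ell)$ in total. By Lemma A.5 there are $O(b\ell)$ repetitions over all calls, at total cost $O(b^2\ell^2)$. At the end $K\supseteq K_0$ and $|w_*\cdot X|\le2p_*\tau$ on $K$. Intersecting with $\{a=1\}$ and using (2) completes the proof. ∎

### A.4 Variance reduction

By (1), the vector $X$ from step 2 of Section 3.4 satisfies
$$\mathbb EXX^\top\preceq I,\qquad |X|^2\le R^2:=2n/\zeta^2,\qquad \operatorname{Var}(X^\top AX)\le\rho\zeta^{-2}\|A\|_F^2 .$$
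Since $\rho=n^{1/3}$, Lemma A.2 gives $\mathbb E\Omega^4=\tilde O(n^2)$. Below, $\Sigma$ abbreviates $\Sigma_U$ for the query of step 3.

**Lemma A.6.** Let $z$ be a vector with $|z|=\tilde O(1)$, and let
$$g=\mathbb E\big[2\Sigma z\cos(z\cdot D)-D\sin(z\cdot D)\big].$$
If the constant in the definition of $s$ is large enough, then $\mathbb E|r(y)-g|^2\le1/100$ for $y\sim N(z,sI)$.

*Proof.* Write $y=z+\xi$, $\varphi=e^{iz\cdot D}$ and $\mathbf a=2\Sigma z+iD$. Let $H_j$ be the Hermite tensors for $N(0,sI)$. Then
$$\omega:=e^{i\xi\cdot D+s|D|^2/2}=\sum_{j\ge0}\frac{i^j}{j!}\langle D^{\otimes j},H_j(\xi)\rangle,\qquad (\xi-isD)\,\omega=-i\nabla_D\,\omega .$$
Substituting in (4) gives $r(y)=\sum_j\frac{i^j}{j!}\langle T_j,H_j(\xi)\rangle$, with contraction over the last $j$ indices, where
$$T_j=\mathbb E\big[\varphi\,\big(\mathbf a\otimes D^{\otimes j}-2ij\,\Sigma\otimes D^{\otimes(j-1)}\big)\big].$$
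Here $T_0=g$. By orthogonality of the Hermite tensors,
$$\mathbb E|r(y)-g|^2\le\sum_{j\ge1}\frac{s^j}{j!}\|T_j\|_F^2 . \tag{11}$$

Put $\Xi_D=DD^\top-2\Sigma$. For symmetric $A$, (1) gives
$$\mathbb E\langle A,\Xi_D\rangle^2=\mathbb E\big[2\operatorname{Var}(\bar X^\top A\bar X|U)+4\operatorname{tr}(A\Sigma A\Sigma)\big]\le8\rho\|A\|_F^2 .$$
We also have $\mathbb EDD^\top\preceq2I$, $\mathbb E|\Sigma z|^2\le\rho|z|^2$ and $\mathbb E\|\Sigma\|_F^2\le\rho n$.

*The term $j=1$.* We have $T_1=\mathbb E[\varphi(2\Sigma z\otimes D+i\Xi_D)]$. By (5), $\|T_1\|_F^2=\tilde O(\rho)$.

*The term $j=2$.* We have
$$T_2=\mathbb E\big[\varphi\,\big(\mathbf a\otimes\Xi_D+4\Sigma z\otimes\Sigma+2iD\otimes\Sigma-4i\Sigma\otimes D\big)\big].$$
Apply (6) to the second summand and (5) to the others. This gives $\|T_2\|_F^2=\tilde O(\rho n)=\tilde O(n^{4/3})$.

*The terms $j\ge3$.* Writing each squared norm with an independent copy,
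$$\|T_j\|_F^2\le C\,\mathbb E\big[|\Sigma z||\tilde\Sigma z||\Omega|^j+|\Omega|^{j+1}+j^2\operatorname{tr}(\Sigma\tilde\Sigma)|\Omega|^{j-1}\big].$$
These terms of (11) therefore sum to at most $Cs^3\,\mathbb E[e^{s|\Omega|}W]$, where
$$W=|\Sigma z||\tilde\Sigma z||\Omega|^3+\Omega^4+\operatorname{tr}(\Sigma\tilde\Sigma)\,\Omega^2 .$$
We have $\mathbb E|\Sigma z|^4\le\rho^3|z|^4$ and $4\operatorname{tr}\Sigma\tilde\Sigma=\mathbb E[\Omega^2|U,\tilde U]$. Hölder's inequality gives
$$\mathbb EW\le\rho^{3/2}|z|^2(\mathbb E\Omega^4)^{3/4}+2\,\mathbb E\Omega^4=\tilde O(n^2).$$
Also $W\le e^{O(\ell)}$ always. The quantity $s^2\rho R^2$ can be made smaller than any fixed power of $\varepsilon/\ell$. So, by the first bound of Lemma A.2, the event $|\Omega|>1/s$ contributes at most $1$ to $\mathbb E[e^{s|\Omega|}W]$.

Altogether (11) is $\tilde O(sn^{1/3}+s^2n^{4/3}+s^3n^2)$, with hidden factors that do not depend on $s$. This is at most $1/100$ for our choice of $s$. ∎

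**Lemma A.7.** Suppose that $t$ is an increasing affine function of $v\cdot X$, where $|v|=1$, and that
$$\mathbb E\big[v^\top\Sigma v\;\mathbb 1\{\text{the cell }U\text{ is unsolved}\}\big]>\tfrac12 .$$
Then option (B) gives $v\cdot\hat r\ge\beta/3$ with probability $\exp(-\tilde O(n^{2/3}))$.

*Proof.* Write $\operatorname{sgn}t=\operatorname{sgn}(v\cdot X-t_0)$. We have $|t_0|\le R$, since otherwise every cell is solved.

By Jackson's theorem, a $(1/\mu)$-Lipschitz function on $[-2R,2R]$ is uniformly within $CR/(\mu d)$ of a polynomial of degree $d$. Apply this to the ramp that equals the sign outside $(-\mu,\mu)$, and rescale the polynomial to be bounded by $1$. The uniform error is at most $\varepsilon/2$. Thus every unsolved cell has $\Pr(|v\cdot X-t_0|<\mu\mid U)>\varepsilon/2$, and so
$$\Pr(|v\cdot D|\le2\mu\mid U)\ge\varepsilon^2/4 .$$

The even function $\phi(\lambda)=\mathbb E[v^\top\Sigma v\,\cos(\lambda v\cdot D)]$ is at most $1$. For $\lambda\sim N(0,1/(4\mu^2))$ its mean is
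$$\mathbb E\big[v^\top\Sigma v\;e^{-(v\cdot D)^2/(8\mu^2)}\big]\ge\varepsilon^2/14 .$$
Each of the events $|\lambda|<2/\beta$ and $|\lambda|>1/(\mu\sqrt\beta)$ has probability at most $\beta$. Hence $\phi(\lambda)\ge\beta$ for some $\lambda\in[2/\beta,\,1/(\mu\sqrt\beta)]$.

Take $z=\lambda v$ in Lemma A.6. Then $v\cdot g\ge2\lambda\beta-\sqrt2$ and $|g|\le2\lambda+\sqrt2$. The integrand in (4) has norm at most $(1+|y|)\exp(\tilde O(n^{1/3}))$. So, for $y\sim N(z,sI)$, the simulated estimate is within $1/2$ of $g$ with probability at least $1/2$. Its inner product with $v$ is then at least $\lambda\beta$, and its norm is at most $3\lambda$. Now apply (7). ∎

**Proof of Theorem 5.4.** Stop as soon as a round begins in a solved state. Otherwise let $\sigma^2=\operatorname{Var}t$, which is positive.

Step 1 leaves the procedure with probability at most $\zeta$. If it does not, then $X_0/\sqrt2$ has second moment at most $I$. After step 2 we can write $t=\text{const}+\sigma'\,v\cdot X$ with $|v|=1$, where $\sigma'^2$ is the posterior variance of $t$ plus $2\zeta\sigma^2$. Counting $\sigma'$ as $0$ if we have left, $\mathbb E\sigma'^2\le(1+2\zeta)\sigma^2$.

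If the hypothesis of Lemma A.7 fails, take option (A). The expected variance in unsolved cells is then at most $\sigma'^2/2$.

Otherwise take option (B). The query determines $\hat r\cdot X$ to within $\sqrt\zeta$. So the expected posterior variance is at most
$$\sigma'^2\Big(\sqrt{1-\beta^2/9}+\sqrt\zeta\Big)^2 .$$

Call a state *active* if it is unsolved and we have not left. In both cases a round multiplies $\mathbb E[\operatorname{Var}(t)\,\mathbb 1_{\text{active}}]$ by at most $1-\beta^2/20$.

Every unsolved state satisfies
$$\Pr(|t|\ge\tau/2)\le\frac{32\operatorname{Var}t}{\varepsilon\tau^2}.$$
For $|\mathbb Et|\le\tau/4$ this is Chebyshev's inequality. For $|\mathbb Et|>\tau/4$, the constant $\operatorname{sgn}\mathbb Et$ errs with probability above $\varepsilon/2$, so Chebyshev's inequality makes the right side at least $1$.

The probability in the theorem is therefore at most
$$k_1\zeta+\frac{128p_*^2}\varepsilon\Big(1-\frac{\beta^2}{20}\Big)^{k_1}\le\frac h4 .$$
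By Lemmas A.1 and A.7, each of the $k_1=\tilde O(1)$ rounds costs $\tilde O(n^{2/3})$. ∎

### A.5 Features and prediction

**Lemma A.8.** From any state, a stage can be guided to a solved state at expected cost $\tilde O(n^{2/3})$.

*Proof.* Give a solved state potential $0$. Give any other state potential $1$ plus the entropy of $J$. Stop when the state is solved. We show that the expected cost of each pass is at most $\tilde O(n^{2/3})$ times its expected decrease in potential.

If Assumption 5.1 fails for some $\rho$, then $\rho<64n$, and we take action (I). It costs $O(n\ell/\rho)$ and lowers the expected potential by at least $\theta^2n^{1/3}/(2\rho)$.

Otherwise take action (II), which costs $\tilde O(n^{2/3})$ by Theorems 5.2–5.4. Let $\mathcal T=\{J\ge j_*\}$, so that $\Pr(\mathcal T)>h$. Condition on the guesses that produce $K_*$. There are two cases.

* If $\Pr(K_*|\mathcal T)<1/2$, then $\Pr(K_*)\ge3/4$ and Pinsker's inequality give $I(J;\mathbb 1_{K_*})\ge h/8$.
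* Otherwise $\Pr(\mathcal T\cap K_*)\ge h/2$. By Theorem 5.4, the pass ends in a solved state with probability at least $h/4$.

Queries never increase the expected entropy. So in both cases the expected potential falls by at least $h/8$.

The initial potential is at most $1+\log(2B+1)$, and summing over passes bounds the expected cost. Each pass costs at least $\log2$, so the stage ends almost surely. ∎

**Proof of Theorem 5.5.** Let $f=g(f_1,\dots,f_k)$, and guide stage $i$ for $f_i$. The expected total cost is at most some $c_*=k\,\tilde O(n^{2/3})$.

The polynomial found in a stage remains bounded on later states. It also keeps its expected error, by the martingale property. Substitute these $k$ polynomials into the multilinear extension of $g$, which is $1$-Lipschitz in each coordinate on $[-1,1]^k$. For a history $T$ with final state $\pi_T$, this gives a polynomial $P_T$ of degree at most $kd$, bounded by $1$ on $\operatorname{supp}\pi_T$.

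Cut the run after $c_*/(\varepsilon\log2)$ passes, and put $P_T=0$ if this happens. It happens with probability at most $\varepsilon$. Let $\mathbb P$ be the joint law of the guided history $T$ and a point $x\sim\pi_T$. Then
$$\mathbb E_{\mathbb P}|P_T(x)-f(x)|\le(k+1)\varepsilon .$$

Let $\mathbb Q$ be the law of a blind history. The density of $\mathbb P$ with respect to $\pi_0\times\mathbb Q$ is
$$\varrho(x,T)=W(T)\,\frac{\pi_T(x)}{\pi_0(x)},$$
where $W(T)$ is the likelihood ratio of the guesses. The chain rule gives $\mathbb E_{\mathbb P}\log\varrho\le c_*$. The negative part of $\log\varrho$ has mean at most $1$. Hence $\mathbb P(\varrho>\varrho_*)\le\varepsilon$ for $\varrho_*=e^{(c_*+1)/\varepsilon}$.

Take $N_2=\lceil\varrho_*/\varepsilon^2\rceil$ blind histories $T_j$, and define
$$F(x)=\frac1{N_2}\sum_j\varrho(x,T_j)P_{T_j}(x).$$
This function belongs to $\mathcal F$, and its mean is $\mathbb E_{\mathbb P}[P_T(x)\mid x]$. The terms with $\varrho\le\varrho_*$ contribute variance at most $\varrho_*/N_2\le\varepsilon^2$. The remaining terms have expected $L_1(\pi_0)$ norm at most $\varepsilon$. So $F$ is within $3\varepsilon$ of its mean in expected $L_1(\pi_0)$ norm, which proves the error bound.

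The dimension is at most $N_2(n+1)^{kd}$. The normalizations required by Lemma A.1 hold in blind runs as well. So each pass takes expected time $\mathrm{poly}(N)\exp(\tilde O(n^{1/3}))$. ∎

**Proof of Theorem 5.6.** Fix a comparator $f$. Pool the $N$ stored examples with a fresh labeled example. The space $\mathcal F$ depends on the pool only through the empirical distribution of its inputs.

Suppose first that the $N_1$ regression examples are drawn from the whole pool. We follow the analysis of Kalai, Klivans, Mansour and Servedio (2008). A uniform threshold in $[-1,1]$ errs on $(x,y)$ with probability at most $|F(x)-y|/2$. Thresholds of functions in $\mathcal F$ have VC dimension at most $\mathsf D+1$. Hence the expected error on the pool is at most
$$\mathrm{err}_{\rm pool}(f)+\tfrac12\min_{F\in\mathcal F}\mathbb E_{\pi_0}|F-f|+C\sqrt{\mathsf D/N_1}.$$

By exchangeability, the expected error on the fresh example equals the expected error on the pool. Drawing only from the stored examples changes it by at most $N_1/N\le\varepsilon$. Halting the computation at $1/\varepsilon$ times the bound on its expected duration changes it by at most $\varepsilon$. By Theorem 5.5, the hypothesis therefore has expected error at most $\mathrm{opt}+Ck\varepsilon$.

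Now run the construction with $c\varepsilon/k$ in place of $\varepsilon$, so that the expected error is at most $\mathrm{opt}+\varepsilon/4$. By Markov's inequality, the error is at most $\mathrm{opt}+\varepsilon/2$ with probability $\Omega(\varepsilon)$. Build $O(\varepsilon^{-1}\log(2/\delta))$ independent hypotheses, and return the best on a validation sample of size $O(\varepsilon^{-2}\log(2/(\varepsilon\delta)))$. Since $\log B=O(\log(2nL))$, the resource bounds are as stated. ∎
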